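\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,enumitem}
\usepackage[colorlinks=true]{hyperref}
\newcommand{\RR}{\mathbb R}
\newcommand{\TT}{\mathbb T}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\eps}{\varepsilon}
\newcommand{\im}{\mathrm i}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title[Unstable manifolds without a gap condition]{Unstable manifolds of two-dimensional Euler flows without a gap condition}
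\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the unstable manifold theorem for every smooth steady solution of the Euler equations on the two-dimensional torus. No relation is assumed between the unstable eigenvalues and the Lyapunov exponent of the steady flow. The manifold is unique among solutions with bounded vorticity and is of class $C^1$ in $L^1$. The main step is an almost optimal bound on the filamentation of vorticity near split separatrices, obtained by approximating solutions with semialgebraic functions of subexponential complexity. We also show that a spectral instability is always triggered, at the nonlinear level, by arbitrarily small multiples of a single Fourier mode. For the Taylor--Green vortex we obtain a two-dimensional unstable manifold and determine the critical H\"older exponent of the solutions on it, which equals the growth rate. In particular, no other smooth solution converges exponentially to this analytic, linearly unstable flow.
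\end{abstract}

\maketitle

\section{Introduction}

The vorticity of an ideal incompressible fluid on $\TT^2=\RR^2/(2\pi\mathbb Z)^2$ satisfies
\begin{equation}\label{euler}
\partial_t\omega+u\cdot\nabla\omega=0,\qquad u=\cK\omega:=\nabla^\perp\Delta^{-1}\omega,\qquad \nabla^\perp=(-\partial_2,\partial_1).
\end{equation}
By a \emph{solution} we always mean one with bounded vorticity of mean zero. Such solutions are global, are determined by their value at one time, and are transported by their flow \cite{Yud}.

Let $\Omega\in C^\infty(\TT^2)$ be a steady solution and $U=\cK\Omega$. The perturbation $w=\omega-\Omega$ obeys
\[
\partial_tw=\cL w-\cK w\cdot\nabla w,\qquad \cL:=-U\cdot\nabla+B,\qquad Bw:=-\cK w\cdot\nabla\Omega .
\]
The spectrum of $\cL$ in $L^2$ with positive real part consists of isolated eigenvalues of finite multiplicity. For $\gamma>0$, let $E_\gamma$ be the finite-dimensional real spectral subspace of the eigenvalues with real part larger than $\gamma$, and let $\Pi_\gamma$ be the spectral projection onto it.

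The basic question about the dynamics near $\Omega$ is whether $E_\gamma$ is tangent to an invariant manifold of \eqref{euler}. Lin and Zeng \cite{LZ} proved that it is, provided that the unstable eigenvalues are separated from the rest of the spectrum by a sufficiently large multiple of the Lyapunov exponent
\[
\mu:=\lim_{t\to\infty}t^{-1}\log\|DX^0_{0,t}\|_{L^\infty},
\]
where $X^0_{0,t}$ is the flow of $U$. This is no restriction for shear flows, which have $\mu=0$. It is a serious one when $U$ has a hyperbolic stagnation point. For example, Cao-Labora, Colombo, Dolce and Ventura \cite{CCDV} showed that the Taylor--Green vortex is spectrally unstable with growth rate at most $0.17$, whereas $\mu=1$. Our main result removes the gap condition.

\begin{theorem}\label{main}
Let $\Omega$ be any smooth steady solution, and let $\gamma>0$ not be the real part of an eigenvalue of $\cL$. There are $\delta,r_0,\theta,C>0$ with the following properties.
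\begin{enumerate}[label=\textup{(\roman*)}]
\item For each $a\in E_\gamma$ with $|a|<r_0$ there is exactly one solution $\omega_a$ such that
\[
\Pi_\gamma(\omega_a(0)-\Omega)=a,\qquad \|\omega_a(t)-\Omega\|_{L^\infty}\le\delta e^{\gamma t}\quad(t\le0).
\]
It satisfies $\|\omega_a(t)-\Omega-e^{t\cL}a\|_{L^\infty}\le C|a|^{1+\theta}e^{\gamma t}$ for $t\le0$.
\item The map $a\mapsto\omega_a(0)$ is of class $C^1$ with values in $L^1(\TT^2)$. Its image $W_\gamma$ is a locally invariant submanifold, tangent to $E_\gamma$ at $\Omega$.
\item If a solution satisfies $\|\omega(t)-\Omega\|_{L^1}=O(e^{\gamma t})$ as $t\to-\infty$, then $\omega(t)\in W_\gamma$ for all sufficiently negative $t$.
\item $W_\gamma\subset C^\alpha\cap W^{1,1/(1-\alpha)}$ for every $\alpha\in(0,1)$ with $\alpha\mu<\gamma$.
\end{enumerate}
\end{theorem}

The symmetry $\omega(t)\mapsto-\omega(-t)$ gives the corresponding stable manifolds. The solutions on $W_\gamma$ need not be smooth, but they describe how smooth solutions leave $\Omega$.

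\begin{theorem}\label{smooth}
Suppose that the largest real part $\sigma$ of an eigenvalue of $\cL$ is positive, and let $\gamma\in(0,\sigma)$ exceed all the other real parts. Let $w_0\in C^1(\TT^2)$ have mean zero and $\Pi_\gamma w_0\ne0$. Let $\omega^\eps$ be the solution with initial datum $\Omega+\eps w_0$. There are $c_0,C>0$ and, for small $\eps>0$, times $0<t_\eps\le C|\log\eps|$ such that
\[
\|\cK\omega^\eps(t_\eps)-U\|_{L^2}\ge c_0 .
\]
Every sequence $\eps\to0$ has a subsequence along which $\omega^\eps(t_\eps+\cdot)$ converges, locally uniformly on $(-\infty,0]\times\TT^2$, to a solution $\omega_a$ with $a\neq0$.
\end{theorem}

By density, $w_0$ can be taken to be a single Fourier mode. Thus spectral instability implies nonlinear instability from any Sobolev or analytic norm to the energy norm, however rough the eigenfunctions are.

\subsection{A bound on filamentation}
The existence statement in Theorem \ref{main} and the instability in Theorem \ref{smooth} follow from estimates on the size of one solution. Uniqueness and differentiability require the comparison of two solutions, and this is where the difficulty lies. Their difference $z=w^2-w^1$ is forced by $\cK z\cdot\nabla w^1$, and we have
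\begin{equation}\label{kato}
\|\cK z\cdot\nabla g\|_{L^1}\le C[g]\,\|z\|_{L^1},\qquad
[g]:=\sup_{y\in\TT^2}\int_{\TT^2}\frac{|\nabla g(x)|}{|x-y|}\,dx .
\end{equation}
Vorticity produced at a time $s\ll0$ has size $e^{\gamma s}$, and the flow can then multiply its gradient by $e^{\mu|s|}$. In the steady flow this happens only on a very small set. The perturbation, however, may split the separatrices, so that filaments fold and return to the hyperbolic points many times. The next theorem says that this costs almost nothing in the seminorm $[\,\cdot\,]$.

\begin{theorem}\label{filament}
Let $0<\eps<\gamma$. There is $C=C(\Omega,\gamma,\eps)$ such that every solution $\Omega+w$ with $\|w(t)\|_{L^\infty}\le e^{\gamma t}$ for $t\le0$ has $w(t)\in W^{1,1}$ and
\[
[w(t)]\le Ce^{(\gamma-\eps)t}\qquad(t\le0).
\]
\end{theorem}

The proof counts folds. We show that on a time interval $[-Mn,-n]$ the solution can be approximated, with an error smaller than any exponential in $n$, by semialgebraic functions of complexity $e^{o(n)}$. Such a function oscillates only $e^{o(n)}$ times on any line. The steady flow has this approximation property because it has zero entropy, and we show that the property survives all the operations that build the solution out of the steady flow.

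\subsection{Application to the Taylor--Green vortex}
Let $\Omega=2\sin x\sin y$. By \cite[Theorem 1.1]{CCDV}, the spectrum of $\cL$ in the open right half-plane consists of two simple eigenvalues $\lambda_\star,\bar\lambda_\star$, with
\begin{equation}\label{box}
\lambda_\star\in[0.1,0.17]-\im[0.57,0.63].
\end{equation}

\begin{theorem}\label{TG}
Let $\Omega=2\sin x\sin y$ and $\sigma=\Re\lambda_\star$. There is a two-dimensional $C^1$ manifold which contains, for all sufficiently negative times, every solution that converges exponentially to $\Omega$ in $L^1$ as $t\to-\infty$. If $\omega\not\equiv\Omega$ is such a solution, then at every time
\[
\omega(t)\in C^\alpha\quad\text{for }\alpha<\sigma,\qquad\qquad \omega(t)\notin C^\alpha\quad\text{for }\alpha>\sigma .
\]
The eigenfunction of $\lambda_\star$ also fails to be $C^\alpha$ for $\alpha>\sigma$.
\end{theorem}

The same holds as $t\to+\infty$, by the symmetry $\omega\mapsto-\omega(-t,x+\pi,y)$. So the H\"older range in Theorem \ref{main}(iv) is sharp up to its endpoint. Moreover, the unstable manifold theorem without a gap condition is \emph{false} in a smooth phase space, such as that of $H^3$ velocities.

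Theorem \ref{TG} uses the computer-assisted result \eqref{box} of \cite{CCDV}. Nothing else in this paper relies on a computer. We do not treat domains with boundary or centre manifolds, and we do not claim differentiability in norms stronger than $L^1$.

\subsection{Related literature}
The passage from linear to nonlinear instability in ideal fluids was studied by Friedlander, Strauss and Vishik \cite{FSV}, Grenier \cite{Gre}, Bardos, Guo and Strauss \cite{BGS}, and Vishik and Friedlander \cite{VF}, under additional assumptions on the spectrum or on the regularity of the eigenfunctions. Lin \cite{Lin} proved instability in the energy norm with no condition on the growth rate, for perturbations that are small in a space $W^{1,p}$ containing the eigenfunction. Theorem \ref{smooth} is a refinement of his theorem. Lin used the fact that the stretching of a steady planar flow is subexponential on average, and Theorem \ref{filament} is a nonlinear counterpart of that idea.

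The closest result to Theorem \ref{main} is \cite{LZ}. It holds in any dimension, allows boundaries, and yields smoother manifolds in Sobolev spaces, under the gap condition described above. Lin, Wang and Zeng \cite{LWZ} recently treated stratified fluids, again for a sufficiently separated unstable spectrum.

The limited regularity of the Taylor--Green eigenfunction was predicted in \cite[Section 4]{CCDV} by a heuristic argument, which leads to an integral over the separatrix whose nonvanishing is left to numerics. Lemma \ref{melnikov} proves that this integral is not zero.

Measuring a function by the complexity of its semialgebraic approximations is an idea of Yomdin \cite{Yom05}. We also use the reparametrization lemma of Yomdin and Gromov \cite{Yom87,Gro}, and their device of cutting an interval where derivatives change sign. The final construction is the Lyapunov--Perron method.

\section{The equation along trajectories}

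Fix $\gamma>0$. Constants may depend on $\Omega$ and $\gamma$. Put
\[
\Lambda=1+\|\nabla U\|_{L^\infty},\qquad\theta=\min\Big\{\frac12,\frac{\gamma}{4\Lambda}\Big\},\qquad
\|z\|_{\beta,p}=\sup_t e^{-\beta t}\|z(t)\|_{L^p}.
\]
Time ranges over an interval with left endpoint $t_0$. Unless stated otherwise this interval is $(-\infty,0]$. We let $\cK$ vanish on constants. It is the convolution with a kernel that differs from $x^\perp/(2\pi|x|^2)$ by a smooth function on $[-\pi,\pi]^2$.

\subsection{The nonlinear term}
For bounded $w(t,x)$, let $X^w_{t,s}$ be the flow of $U+\cK w$ from time $t$ to time $s$. It preserves area. Define
\[
T_wf(t,x)=\int_{t_0}^tf(s,X^w_{t,s}x)\,ds,\qquad \cN(w)=(T_w-T_0)Bw .
\]
Differentiating $\Omega$ along trajectories shows that $\Omega+w$ is transported by $X^w$ if and only if
\begin{equation}\label{duhamel}
w(t)=w(t')\circ X^w_{t,t'}+\int_{t'}^t(Bw)(s)\circ X^w_{t,s}\,ds\qquad(t'\le t).
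\end{equation}

\begin{lemma}\label{basic}
Let $\|w\|_{\gamma,\infty}\le\delta\le1$ on a subinterval of $(-\infty,0]$. There are $C$ and $\alpha_0\in(0,1)$, depending only on $\Omega$ and $\gamma$, such that the following hold.
\begin{enumerate}[label=\textup{(\alph*)}]
\item $\|(T_w-T_0)Bz(t)\|_{L^p}\le C(\delta e^{\gamma t})^\theta e^{\beta t}\|z\|_{\beta,p}$ for $p\in\{1,\infty\}$ and $\beta\ge\gamma/2$.
\item The space-time $C^{\alpha_0}$ norm of $T_wBz$, restricted to times at most $t$, is at most $Ce^{\gamma t}\|z\|_{\gamma,\infty}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Gr\"onwall's inequality gives
\begin{equation}\label{gronwall}
|X^w_{t,s}-X^0_{t,s}|\le Ce^{\Lambda(t-s)}\sup_{s\le t'\le t}\|w(t')\|_{L^\infty}\qquad(s\le t).
\end{equation}
For $z\in L^p(\TT^2)$, the function $f=Bz$ satisfies $\|f(\cdot+h)-f\|_{L^p}\le C|h|^\theta\|z\|_{L^p}$. Let $X,Y$ preserve area, with $|X-Y|\le\rho$. Averaging the triangle inequality over the disc of radius $\rho$ about $Xx$ gives
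\[
|f(Xx)-f(Yx)|\le\frac C{\rho^{2}}\int_{|h|\le2\rho}\big(|f(Xx+h)-f(Xx)|+|f(Yx+h)-f(Yx)|\big)\,dh .
\]
Hence
\begin{equation}\label{compose}
\|(Bz)\circ X-(Bz)\circ Y\|_{L^p}\le C\rho^\theta\|z\|_{L^p}.
\end{equation}
Part (a) follows by integration in $s$, since $\theta\Lambda\le\beta/2$.

The velocity $\cK w(s)$ is log-Lipschitz with constant $Ce^{\gamma s}$. Let $d(s)$ be the distance between two trajectories on $\TT^2$ and $\ell=\log(100/d)$. Then $|\ell'|\le\Lambda+Ce^{\gamma s}\ell$. Therefore $d(s)\le Cd(t)^\kappa e^{\Lambda(t-s)}$ for $s\le t$, with $\kappa=e^{-C/\gamma}$. Since $\|Bz\|_{C^\theta}\le C\|z\|_{L^\infty}$, this proves the spatial bound in (b), with $\alpha_0=\kappa\theta$. The bound in time follows because the derivative of $T_wBz$ along trajectories is $Bz$.
\end{proof}

For $\delta\le1$, let $\cS_\delta$ be the set of $w$ such that $\Omega+w$ is a solution and $\|w\|_{\gamma,\infty}\le\delta$.

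\begin{lemma}\label{ancient}
If $\Omega+w$ is a solution and $\|w\|_{\gamma,1}<\infty$, then $\|w\|_{\gamma,\infty}<\infty$ and
\begin{equation}\label{volterra}
w=T_wBw=T_0Bw+\cN(w).
\end{equation}
Conversely, \eqref{volterra} and $\|w\|_{\gamma,\infty}\le\delta$ imply $w\in\cS_\delta$. On $\cS_\delta$ we have
\begin{equation}\label{holder}
\|w(t)\|_{C^{\alpha_0}}+\|\cK w(t)\|_{C^{1,\alpha_0}}\le C\delta e^{\gamma t}.
\end{equation}
\end{lemma}

\begin{proof}
Letting $t'\to-\infty$ in \eqref{duhamel} gives \eqref{volterra}. The operator $B$ maps $L^1\to L^{3/2}\to L^3\to L^\infty$, and $T_w$ is bounded in every norm $\|\cdot\|_{\gamma,p}$. Three applications of \eqref{volterra} give the $L^\infty$ bound. Conversely, \eqref{volterra} implies \eqref{duhamel} and that $w$ has mean zero. Finally, \eqref{holder} follows from Lemma \ref{basic}(b) and Schauder estimates.
\end{proof}

We will use the following identity twice. Let $w^1,w^2$ have Lipschitz velocities, let $z=w^2-w^1$, and let $g=T_{w^1}Bw^1$. Suppose that $[g(t)]$ is integrable in time. Then $(\partial_t+(U+\cK w^2)\cdot\nabla)g=Bw^1+\cK z\cdot\nabla g$. Integrating along $X^{w^2}$, we get
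\begin{equation}\label{difference}
\cN(w^2)-\cN(w^1)=(T_{w^2}-T_0)Bz-T_{w^2}(\cK z\cdot\nabla g).
\end{equation}

\subsection{The linear equation}
On $C^0(\TT^2)$ and on $L^p(\TT^2)$, $1\le p<\infty$, the operator $-U\cdot\nabla$ generates a group of isometries and $B$ is compact. A compact perturbation of a generator does not change the essential growth bound, so that of $e^{t\cL}$ is at most zero \cite[Sections IV.2 and V.3]{EN}. If $a$ is an unstable generalized eigenfunction, then $y=e^{t\cL}a$ satisfies $y=T_0By$. The preceding proofs then show that $a$ is continuous. So $E_\gamma$ and $\Pi=\Pi_\gamma$ do not depend on the space.

Suppose that $\gamma$ is not the real part of an eigenvalue. Then there is $\eta>0$ such that, in $C^0$ and in $L^1$,
\[
\|e^{t\cL}(1-\Pi)\|\le Ce^{(\gamma-\eta)t}\quad(t\ge0),\qquad \|e^{t\cL}\Pi\|\le Ce^{(\gamma+\eta)t}\quad(t\le0).
\]
Let $Z_\infty$ and $Z_1$ be the spaces of continuous functions on $(-\infty,0]$, with values in $C^0$ and $L^1$ respectively, for which $\|\cdot\|_{\gamma,\infty}$ and $\|\cdot\|_{\gamma,1}$ are finite. The operator
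\[
\cG f(t)=f(t)-e^{t\cL}\Pi f(0)-\int_t^0e^{(t-s)\cL}\Pi Bf(s)\,ds+\int_{-\infty}^te^{(t-s)\cL}(1-\Pi)Bf(s)\,ds
\]
is bounded on both, and $\Pi\cG f(0)=0$. For $w,f\in Z_\infty$, the equation $w=T_0Bw+f$ says that $y=w-f$ is a mild solution of $y'=\cL y+Bf$. By variation of constants, \eqref{volterra} together with $\Pi w(0)=a$ is therefore equivalent to
\begin{equation}\label{LP}
w=e^{t\cL}a+\cG\cN(w).
\end{equation}

\section{Tame sequences of functions}

\subsection{Definitions}
A \emph{sign cell} of a finite family of polynomials is a maximal set on which each of them has a fixed sign $+$, $-$ or $0$. A subset of $\RR^k$ has \emph{complexity} at most $D\ge2$ if it is a union of sign cells of a family of at most $D$ polynomials of degree at most $D$. The complexity of a function is that of its graph. A union or intersection of $N$ sets of complexity $D$ has complexity at most $ND$.

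We use two standard facts \cite[Chapters 5, 11 and 14]{BPR}. In both, $C$ is independent of $D$.
\begin{enumerate}[label=(S\arabic*)]
\item A set defined from sets of complexity $D$ by a fixed first-order formula, with arbitrary real parameters, has complexity at most $D^C$.
\item A family as above has at most $D^C$ sign cells. A subset of $\RR^k\times\RR$ of complexity $D$ is a union of cells of a cylindrical decomposition having at most $D^C$ cells, each of complexity at most $D^C$. Every cell is either a graph over a set $A\subset\RR^k$ or a band $\{x\in A,\ a(x)<y<b(x)\}$.
\end{enumerate}

We consider sequences $f=(f_n)$, where $f_n$ is defined on a box $Q_n\subset\RR^k$ with sides between $1$ and $O(n)$, and $k$ is fixed. Functions and flows on $\TT^2$ are lifted to $\RR^2$.

\begin{definition}
The sequence $f$ is
\begin{itemize}
\item \emph{simple} if $f_n$ has complexity $e^{o(n)}$ and $\sup|f_n|\le e^{O(n)}$;
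\item \emph{moderate} if $\|f_n\|_{C^\alpha}\le e^{O(n)}$ for some $\alpha\in(0,1)$;
\item \emph{tame} if it is moderate and, for all $K,\eps>0$ and all large $n$, $f_n$ is uniformly within $e^{-Kn}$ of a function of complexity at most $e^{\eps n}$.
\end{itemize}
\end{definition}

By a diagonal argument, a tame sequence differs from a simple one by an error that is $O(e^{-Kn})$ for every $K$. The definitions are unaffected by rescaling $Q_n$ to the unit cube, or by passing from one period to $O(n^2)$ periods. We say that families $\mathcal F_n$ are \emph{uniformly} simple, or uniformly tame, if every selection $f_n\in\mathcal F_n$ has that property. A conclusion that holds ``for large $n$'' for every selection then holds for large $n$ on all of $\mathcal F_n$, since otherwise one could select counterexamples. We often omit the index $n$.

The following properties are immediate from (S1) and the H\"older bounds.
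\begin{enumerate}[label=(T\arabic*)]
\item Sums, products, maxima and compositions of a fixed number of tame sequences are tame. So are their restrictions to slices. A fixed smooth function is tame, by Taylor approximation of high order on small cubes.
\item A moderate sequence is tame if, for every $K$, it is eventually within $e^{-Kn}$ of some tame sequence.
\item A moderate sequence is tame if, for all $K,\eps$ and large $n$, its graph is within Hausdorff distance $e^{-Kn}$ of a set $\Gamma$ of complexity at most $e^{\eps n}$. Indeed, each component is then approximated by $\sup\{y:(x',y)\in\Gamma,\ |x-x'|\le 2e^{-Kn}\}$.
\end{enumerate}

\subsection{Long sums and integrals}
The degree of a sum of $N$ algebraic functions can be exponential in $N$. To control long sums we first replace the summands by piecewise polynomials. In this subsection all boxes are unit cubes.

\begin{lemma}\label{fibre}
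Let $g(x,y)$ be simple on $[0,1]^k\times[0,1]$, and let $K,\eps>0$. There is an integer $r$ and, for large $n$, there are uniformly simple functions $a_\ell\le b_\ell$ and $c_{\ell j}$ of $x$, with $1\le\ell\le e^{\eps n}$ and $0\le j<r$, such that the following holds. For each $x$, the intervals $(a_\ell(x),b_\ell(x))\subset[0,1]$ are disjoint, their total length is at least $1-e^{-Kn}$, and
\[
\Big|g(x,y)-\sum_{j<r}c_{\ell j}(x)y^j\Big|\le e^{-Kn}\qquad\text{for }a_\ell(x)<y<b_\ell(x).
\]
\end{lemma}

\begin{proof}
First let $h\in C^{r+1}(0,1)$ satisfy $|h|\le1$, and suppose that $h',\dots,h^{(r+1)}$ have constant sign. Put $d=\min\{y,1-y\}$. For $1\le j\le r$ the function $|h^{(j)}|$ is monotone. So it is at least $|h^{(j)}(y)|$ on one of the two intervals of length $d/2$ adjacent to $y$. Integrating over that interval and using induction on $j$, we get $|h^{(r)}(y)|\le C_rd^{-r}$.

Let $\rho$ be a small power of $1/2$. Divide $[\rho,1-\rho]$ dyadically according to $d$, and divide each dyadic interval into about $C_r\rho^{-1/r}$ equal parts. On every part, $h$ is within $\rho$ of its interpolating polynomial at $r$ equally spaced nodes. This partition does not depend on $h$. It has $O(\rho^{-1/r}|\log\rho|)$ parts, each of length at least $\rho^2/C_r$.

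Now choose $\rho$ comparable to $e^{-(K+1)n}/(1+\sup|g|)$, and fix $r$ so large that the number of parts is eventually at most $e^{\eps n/2}$. Let $Z$ consist of the points $(x,y)$ such that either $y\in\{0,1\}$, or $g(x,\cdot)$ fails near $y$ to be $C^{r+1}$ with derivatives of constant sign. The fibres of $Z$ are finite, because $g(x,\cdot)$ is semialgebraic. By (S1), $Z$ has complexity $e^{o(n)}$. By (S2), there are $e^{o(n)}$ disjoint bands that avoid $Z$ and cover all but finitely many points of each segment $\{x\}\times[0,1]$.

Discard the fibres of these bands that are shorter than $e^{-(K+1)n}$. Rescale the others to $(0,1)$, and apply the partition and the interpolation above. This defines $a_\ell,b_\ell,c_{\ell j}$, which we extend by zero. They have complexity $e^{o(n)}$ by (S1). They are bounded by $e^{O(n)}$ because the nodes are $e^{-O(n)}$ apart.
\end{proof}

Call $R$ a \emph{spline of size $D$} if there is a family of at most $D$ polynomials of degree at most $D$, on each of whose sign cells $R$ is a polynomial of degree at most $D$. By (S2), $R$ has complexity at most $D^C$. A sum of $N$ splines of size $D$ is a spline of size $ND$.

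\begin{lemma}\label{spline}
Let $g$ be simple and $K,\eps>0$. For large $n$ there is a spline $R$ of size $e^{\eps n}$ such that $|g-R|\le e^{-Kn}$ outside a set of measure $e^{-Kn}$.
\end{lemma}

\begin{proof}
We use induction on the number of variables. With no variables there is nothing to prove. Assume $\eps<1$ and apply Lemma \ref{fibre} with $K+1$. Use the induction hypothesis, with $K+2$, to replace $a_\ell,b_\ell,c_{\ell j}$ by splines $\tilde a_\ell,\tilde b_\ell,\tilde c_{\ell j}$. Set
\[
R(x,y)=\sum_\ell\mathbf 1_{\{\tilde a_\ell(x)<y<\tilde b_\ell(x)\}}\sum_{j<r}\tilde c_{\ell j}(x)y^j .
\]
This is a spline of size $e^{C\eps n}$, where $C$ depends only on the dimension. It is within $e^{-Kn}$ of $g$ unless $x$ is in one of the exceptional sets, or $y$ is outside the intervals of Lemma \ref{fibre}, or $y$ is within $e^{-(K+2)n}$ of one of their endpoints. These cases have total measure at most $e^{-Kn}$. Since $\eps$ is arbitrary, the lemma follows.
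\end{proof}

\begin{proposition}\label{sums}
\textup{(a)} Let $f$ be moderate. Suppose that for all $K,\eps>0$, $f_n$ is eventually within $e^{-Kn}$ of a sum of at most $e^{\eps n}$ functions that are uniformly simple or uniformly tame. Then $f$ is tame.

\textup{(b)} If $f(x,y)$ is tame, then so is $\int_0^1f(x,y)\,dy$.
\end{proposition}

\begin{proof}
(a) We may assume that the summands $g_\ell$ are uniformly simple. Apply Lemma \ref{spline} to each, with a precision $K'$ much larger than $K$, to get splines $R_\ell$. Let
\[
G=\{x:\ |g_\ell(x)-R_\ell(x)|\le e^{-K'n}\ \text{for all }\ell\},\qquad R=\sum_\ell R_\ell .
\]
Both $G$ and $R$ have complexity at most $e^{C\eps n}$, with $C$ depending only on the dimension. The complement of $G$ has measure at most $e^{(\eps-K')n}$, so $G$ is $e^{-Kn}$-dense. On $G$ we have $|f-R|\le2e^{-Kn}$. Since $f$ is moderate and $K,\eps$ are arbitrary, (T3) applies to the graph of $R$ over $G$.

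(b) The integral is moderate. Replace $f$ by a simple approximation and apply Lemma \ref{fibre}. The integral is then approximated, to any exponential precision, by $\sum_{\ell,j}c_{\ell j}(b_\ell^{j+1}-a_\ell^{j+1})/(j+1)$. Now use (a).
\end{proof}

\subsection{Variation of tame functions}

\begin{lemma}\label{variation}
Let $g$ be tame on $\TT^2$, with $\|g\|_{C^{1,\alpha}}\le e^{C_1n}$ for some $\alpha\in(0,1)$. For all $K,\eps>0$ and large $n$,
\[
[g]\le e^{\eps n}\|g\|_{L^\infty}+e^{-Kn}.
\]
\end{lemma}

\begin{proof}
Let $\tilde g$ be a simple approximation of $g$ on a large fixed square, with error smaller than any exponential. On each line, $\tilde g$ has $e^{o(n)}$ intervals of monotonicity. Its variation there is thus at most $V=e^{o(n)}\sup|\tilde g|$. Let $h=e^{-K'n}$. Then
\[
\partial_ig=h^{-1}\big(\tilde g(\cdot+he_i)-\tilde g\big)+O(e^{C_1n}h^\alpha).
\]
The absolute value of the difference quotient has integral at most $V$ on any line parallel to $e_i$. Hence the integral of $|\nabla g|$ over a disc of radius $\rho$ is at most $C\rho V+C\rho^2e^{C_1n}h^\alpha$. In the definition of $[g]$, use this on the $O(n)$ dyadic annuli about $y$ with radius at least $h$. On the remaining disc use $|\nabla g|\le e^{C_1n}$. We get $[g]\le CK'nV+Ce^{C_1n}h^\alpha$, and we take $K'$ large.
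\end{proof}

\subsection{Tame flows}

\begin{lemma}\label{steadyflow}
For every $M$, the steady flow $X^0_{0,t}(x)$ and its derivative $DX^0_{0,t}(x)$ are tame on $[-Mn,Mn]\times\TT^2$.
\end{lemma}

\begin{proof}
Write $\|\cdot\|_r$ for the supremum of the derivatives of orders $1$ to $r$. We use two known results. First, a continuous flow on a compact surface has zero topological entropy \cite{You}. The second is the Yomdin--Gromov lemma \cite{Yom87}, \cite[Section 3]{Gro}: if $g:[0,1]^2\to\RR^2$ satisfies $\|g\|_r\le A$ with $A\ge1$, then the preimage of any unit disc is covered by the images of at most $c_rA^{2/r}$ maps $\chi:[0,1]^2\to[0,1]^2$ with $\|\chi\|_r\le1$ and $\|g\circ\chi\|_r\le1$. Here and below $c_r$ depends only on $r$.

By symmetry we consider $t\ge0$. Let $F=X^0_{0,\tau}$, and fix $\rho$ so small that $\|\rho^{-1}F(\rho\,\cdot)\|_r\le e^{\Lambda\tau}$. For $m\le Mn/\tau$, zero entropy provides a cover of $\TT^2$ by $e^{o(n)}$ sets of the form $\{x:|F^jx-F^jx_0|\le\rho,\ 0\le j\le m\}$. Each of them is covered by the images of at most $(c_re^{2\Lambda\tau/r})^{m+1}$ maps $\zeta$ on $[0,1]^2$ with
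\[
\|\zeta\|_r\le\rho,\qquad\|F^m\circ\zeta\|_r\le\rho .
\]
To pass from $m$ to $m+1$, apply the Yomdin--Gromov lemma to $\rho^{-1}F^{m+1}\circ\zeta$, with $A=c_re^{\Lambda\tau}$. Then cut the domain of $\zeta\circ\chi$ into $c_r$ squares to restore the first bound.

The graph of the flow over $m\tau\le t\le(m+1)\tau$ is thus parametrized by the maps $(t,\xi)\mapsto(t,\zeta(\xi),X^0_{m\tau,t}F^m\zeta(\xi))$. Their derivatives up to order $r$ are bounded independently of $n$. Replace each map by its Taylor polynomials on $O(e^{3Kn/r})$ small cubes, with error at most $e^{-Kn}$. The union of the images of all these polynomial maps has complexity at most
\[
\exp\Big(n\Big(\frac{M\log c_r}{\tau}+\frac{2M\Lambda+3K}{r}\Big)+o(n)\Big).
\]
This is at most $e^{\eps n}$ if we choose first $r$ and then $\tau$ large. Keep the part of this union that lies over the $e^{-Kn}$-neighbourhood of the box, and apply (T3). Finally, the second derivatives of the flow are $e^{O(n)}$, so $DX^0$ is tame by difference quotients and (T2).
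\end{proof}

From now on $I_n=[-Mn,-n]$, where $M\ge2$ is fixed.

\begin{lemma}\label{flow}
Let $w$ be tame on $I_n\times\TT^2$. Then $\cK w$ and $Bw$ are tame. If also $|w|\le e^{-\gamma n}$, then $X^w_{t,s}(x)$ is tame on $I_n^2\times\TT^2$, and $T_w$, with $t_0=-Mn$, preserves tameness. In that case the $C^{1,\alpha}$ norms in $x$ of $\cK w$ and $X^w_{t,s}$ are $e^{O(n)}$ for some $\alpha>0$.
\end{lemma}

\begin{proof}
Replacing $|x|^2$ by $|x|^2+e^{-2Kn}$ in the kernel changes $\cK w$ by $O(e^{-Kn}\sup|w|)$. So $\cK w$ and $Bw$ are tame by (T1), (T2) and Proposition \ref{sums}(b).

Let $|w|\le e^{-\gamma n}$. Schauder estimates give $\|\cK w(t)\|_{C^{1,\alpha}}\le e^{O(n)}$. The logarithmic estimate for singular integrals gives $|\nabla\cK w|\le Cne^{-\gamma n}$. The $C^{1,\alpha}$ bound for the flow follows from Gr\"onwall's inequality.

Extend $w$ to be constant in time on each side of $I_n$. The function $Y(s)=X^0_{s,t}X^w_{t,s}x$ solves
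\[
Y'(s)=V(t,s,Y(s)),\quad Y(t)=x,\qquad V(t,s,y)=\big(DX^0_{s,t}\,\cK w(s)\big)(X^0_{t,s}y).
\]
The field $V$ is tame by Lemma \ref{steadyflow}. Moreover $|V|+|\nabla_yV|\le Cne^{-\gamma n+C|t-s|}$. This is at most $e^{-\gamma n/2}$ for $|t-s|\le cn$, if $c\in(0,1)$ is small and $n$ is large. In that range the $j$-th Picard iterate is within $(ne^{-\gamma n/2})^j$ of $Y$, and for each fixed $j$ it is tame in $(t,s-t,x)$ by Proposition \ref{sums}(b). By (T2), $Y$ and hence $X^w$ are tame in that range. A fixed number of compositions covers all $t,s\in I_n$. The statement about $T_w$ follows from (T1) and Proposition \ref{sums}(b).
\end{proof}

\section{Proof of the bound on filamentation}

\subsection{Solutions are tame}

\begin{proposition}\label{tame}
For every $M\ge2$, every sequence $w=(w_n)$ in $\cS_1$ is tame on $I_n\times\TT^2$.
\end{proposition}

\begin{proof}
The sequence is moderate by Lemma \ref{basic}(b). In this proof all operators and norms are taken on $I_n$, with $t_0=-Mn$. Write $\cA=T_0B$ and $\|\cdot\|=\|\cdot\|_{\gamma/2,1}$. The operator $\cA$ preserves tameness and is bounded in this norm, uniformly in $n$. By \eqref{duhamel} with $t'=t_0$,
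\begin{equation}\label{window}
\|w-\cA w-\cN(w)\|\le Ce^{-\gamma Mn/2}.
\end{equation}
Consider the following statement.
\[
P(K):\quad\text{there is a tame $\tilde w$ with $|\tilde w|\le e^{-\gamma n}$ and $\|w-\tilde w\|\le e^{-Kn}$ for large $n$.}
\]
$P(0)$ holds with $\tilde w=0$. We show that $P(K)$ implies $P(K+\theta\gamma/2)$ as long as $K+\theta\gamma\le\gamma M/2$.

\smallskip
\textbf{Step 1. The nonlinear term.}
Let $\tilde w$ be given by $P(K)$. By Lemma \ref{flow}, $f=\cN(\tilde w)$ and $g=T_{\tilde w}B\tilde w$ are tame, and $\|g(t)\|_{C^{1,\alpha}}\le e^{O(n)}$. Since $|g|\le Cne^{-\gamma n}$, Lemma \ref{variation} gives $\sup_t[g(t)]\le e^{-\gamma n/2}$ for large $n$. Apply \eqref{difference} with $w^1=\tilde w$ and $w^2=w$. By Lemma \ref{basic}(a) and \eqref{kato},
\[
\|\cN(w)-f\|\le Ce^{-\theta\gamma n}\|w-\tilde w\| .
\]
Insert this in \eqref{window} and iterate $k$ times to obtain
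\begin{equation}\label{iterate}
\Big\|w-\cA^kw-\sum_{j<k}\cA^jf\Big\|\le C^ke^{-(K+\theta\gamma)n}.
\end{equation}

\smallskip
\textbf{Step 2. The linear term.}
The term $\cA^kw$ is not small, but it is close to a short sum of tame functions. Fix $\eps\in(0,1]$, and let $S$ be multilinear interpolation on a grid of mesh about $e^{-\eps n}$ in $I_n\times\TT^2$. Put
\[
h_0=w,\qquad s_j=S\cA h_j,\qquad h_{j+1}=\cA h_j-s_j .
\]
By Lemma \ref{basic}(b), $\|h_{j+1}\|_{\gamma,\infty}\le Ce^{-\alpha_0\eps n}\|h_j\|_{\gamma,\infty}$. Therefore
\[
\cA^kw=\sum_{j<k}\cA^{k-1-j}s_j+h_k,\qquad\|h_k\|\le C^ke^{-k\alpha_0\eps n}.
\]
Fix $k\ge(K+\theta\gamma)/(\alpha_0\eps)$. Each $s_j$ is a combination, with bounded coefficients, of $O(ne^{3\eps n})$ hat functions. These are uniformly tame, and so are their images under $\cA,\dots,\cA^{k-1}$.

Together with \eqref{iterate}, this shows that for large $n$ the function $w$ is within $e^{-(K+\theta\gamma/2)n}$, in the norm $\|\cdot\|$, of a sum of at most $e^{4\eps n}$ uniformly tame functions. By Lemma \ref{basic}(b), the summands have $C^\alpha$ norm at most $C^ke^{Cn}$, with $\alpha$ and $C$ independent of $\eps$ and $k$.

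\smallskip
\textbf{Step 3. A diagonal choice.}
For $\eps=1/m$, choose $n_m>n_{m-1}$ such that the following hold for $n\ge n_m$: the conclusion of Step 2 is valid, $C^k\le e^n$, and each summand is within $e^{-mn}$ of a function of complexity $e^{n/m}$. For $n_m\le n<n_{m+1}$, let $F_n$ be the sum obtained with $\eps=1/m$. Then $F$ is moderate, and it is a sum of $e^{o(n)}$ uniformly tame functions. By Proposition \ref{sums}(a), $F$ is tame. Truncating $F$ at the levels $\pm e^{-\gamma n}$ preserves tameness and does not increase $|w-F|$. This proves $P(K+\theta\gamma/2)$.

\smallskip
\textbf{Step 4. Uniform approximation.}
After finitely many steps we reach $P(K)$ with $K\ge\gamma(M-1)/2$. Average $\tilde w$ in $x$ over squares of side $\rho=e^{-Kn/3}$. The result is tame, and it is uniformly within
\[
C\rho^{\alpha_0}+\rho^{-2}e^{-Kn}\le Ce^{-\alpha_0Kn/3}
\]
of $w$. We may run the whole argument with any larger value of $M$ and then restrict to the original interval. So $K$ is arbitrarily large, and (T2) concludes the proof.
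\end{proof}

\subsection{Proof of Theorem \ref{filament}}
Let $w\in\cS_1$. By \eqref{volterra},
\begin{equation}\label{pieces}
w(t)=\int_{-\infty}^tp_{s,t}\,ds,\qquad p_{s,t}=(Bw)(s)\circ X^w_{t,s}.
\end{equation}
It suffices to prove that for every $\eps>0$, uniformly on $\cS_1$,
\begin{equation}\label{piecebound}
[p_{s,t}]\le C_\eps e^{(\gamma-\eps)s}\qquad(s\le t\le0).
\end{equation}
By \eqref{holder}, the fields $U+\cK w$ have a common Lipschitz constant $\Lambda'$. For $w\in\cS_\delta$ we thus have the crude bound
\begin{equation}\label{crude}
[p_{s,t}]\le C\|\nabla p_{s,t}\|_{L^\infty}\le C\delta e^{\gamma s+\Lambda'(t-s)}.
\end{equation}
So we may assume that $|s|$ is large. Fix $M\ge2$, and let $n=\lceil|s|/M\rceil$ and $t'=\min\{t,-n\}$. Then $s,t'\in I_n$ and $0\le t-t'\le n$. By Proposition \ref{tame} and Lemma \ref{flow}, the functions $p_{s,t'}$ are uniformly tame and have $C^{1,\alpha_0}$ norm $e^{O(n)}$. Lemma \ref{variation} gives
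\[
[p_{s,t'}]\le Ce^ne^{\gamma s}+e^{-\gamma Mn}\le Ce^{n+\gamma s}.
\]
Now $p_{s,t}=p_{s,t'}\circ X^w_{t,t'}$. Composition with an area-preserving diffeomorphism with Lipschitz constant $A$ multiplies $[\,\cdot\,]$ by at most $A^2$. Hence $[p_{s,t}]\le Ce^{(2\Lambda'+1)n+\gamma s}$. Choosing $M\ge(2\Lambda'+1)/\eps$ proves \eqref{piecebound}. \qed

\section{Construction of the unstable manifold}

\subsection{Proof of Theorem \ref{main}}

\textbf{Step 1. Existence.}
Give the ball $\{\|w\|_{\gamma,\infty}\le\delta\}$ of $Z_\infty$ the topology of locally uniform convergence. On this ball $\cN$ is continuous, by the stability of log-Lipschitz flows. Its image is equicontinuous by Lemma \ref{basic}(b). The operator $\cG$ is continuous on bounded sets, by dominated convergence. By Lemma \ref{basic}(a), for small $\delta$,
\[
\|\cG\cN(w)\|_{\gamma,\infty}\le C\|w\|_{\gamma,\infty}^{1+\theta}\le\tfrac12\|w\|_{\gamma,\infty}.
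\]
Choose $r_0$ so that $\|e^{t\cL}a\|_{\gamma,\infty}\le\delta/4$ for $|a|<r_0$. The Schauder--Tychonoff theorem yields a solution $w_a$ of \eqref{LP}. Thus $w_a\in\cS_\delta$ and $\Pi w_a(0)=a$. We also get $\|w_a\|_{\gamma,\infty}\le\min\{C|a|,\delta/2\}$, and hence the estimate in (i) for $\omega_a=\Omega+w_a$.

\smallskip
\textbf{Step 2. Uniqueness.}
Take a weighted geometric mean of \eqref{crude} and of \eqref{piecebound} with $\eps=\gamma/4$. For a small $\theta_1\in(0,\theta]$ we obtain
\[
[w(t)]\le C\delta^{\theta_1}e^{\gamma t/2}\qquad(w\in\cS_\delta).
\]
For $w^1,w^2\in\cS_\delta$, define a linear operator on $Z_1$ by
\[
\cD z=(T_{w^2}-T_0)Bz-T_{w^2}(\cK z\cdot\nabla w^1).
\]
Lemma \ref{basic}(a) and \eqref{kato} give
\begin{equation}\label{Dbound}
\|\cD z(t)\|_{L^1}\le C\delta^{\theta_1}e^{(1+\theta_1)\gamma t}\|z\|_{\gamma,1}.
\end{equation}
We choose $\delta$ so that also $\|\cG\cD\|\le1/2$. Since $T_{w^1}Bw^1=w^1$, equations \eqref{difference} and \eqref{LP} show that
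\begin{equation}\label{resolvent}
w^2-w^1=(1-\cG\cD)^{-1}e^{t\cL}\big(\Pi w^2(0)-\Pi w^1(0)\big).
\end{equation}
This proves uniqueness and completes (i).

Small time translates of $w_a$ still lie in $\cS_\delta$, so uniqueness implies that $W_\gamma$ is locally invariant. If $\omega$ is as in (iii), then Lemma \ref{ancient} shows that $\|\omega(\tau+\cdot)-\Omega\|_{\gamma,\infty}\to0$ as $\tau\to-\infty$. So (iii) also follows from uniqueness.

\smallskip
\textbf{Step 3. Differentiability.}
Write $\cD_{a,b}$ for the operator associated with $w^1=w_a$ and $w^2=w_b$. By \eqref{resolvent}, $a\mapsto w_a$ is Lipschitz into $Z_1$. By interpolation with \eqref{holder}, the velocities, and hence the flows, depend continuously on $a$ in $C^1(\TT^2)$, locally uniformly in time. So does each $p_{s,t}$. By \eqref{piecebound} and dominated convergence, $[w_b(t)-w_a(t)]\to0$ as $b\to a$.

It follows that for fixed $z\in Z_1$ the function $\cD_{a,b}z(t)\in L^1$ is continuous in $(a,b)$, locally uniformly in $t$. The extra decay in \eqref{Dbound} upgrades this to continuity in $Z_1$. By the Neumann series, $(1-\cG\cD_{a,b})^{-1}$ is strongly continuous in $(a,b)$. Since $E_\gamma$ has finite dimension,
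\[
R_{a,b}=(1-\cG\cD_{a,b})^{-1}e^{t\cL}:E_\gamma\to Z_1
\]
is continuous in norm. Now \eqref{resolvent} reads $w_b-w_a=R_{a,b}(b-a)$. So $a\mapsto w_a$ is $C^1$, with derivative $R_{a,a}$. As $\cD_{0,0}=0$ and $\Pi w_a(0)=a$, this proves (ii).

\smallskip
\textbf{Step 4. Regularity.}
Given $\eps>0$, choose $\tau$ with $\|DX^0_{\tau,0}\|_{L^\infty}<e^{(\mu+\eps)\tau}$. This is possible because a $2\times2$ matrix of determinant one has the same norm as its inverse. By \eqref{holder}, the same inequality holds for $X^w_{s+\tau,s}$ when $s$ is sufficiently negative. Hence $\|\nabla p_{s,0}\|_{L^\infty}\le Ce^{(\gamma-\mu-\eps)s}$. Interpolate this with $\|p_{s,0}\|_{L^\infty}\le Ce^{\gamma s}$ and with the $L^1$ gradient bound contained in \eqref{piecebound}. The norms of $p_{s,0}$ in $C^\alpha$ and in $W^{1,1/(1-\alpha)}$ are then at most $Ce^{(\gamma-\alpha\mu-\eps)s}$. Now (iv) follows from \eqref{pieces}. \qed

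\subsection{Proof of Theorem \ref{smooth}}
All eigenvalues of $\cL$ on $E_\gamma$ have real part $\sigma$. So there are an integer $m\ge0$ and constants $c_1,C_1>0$ such that, with $A(t)=\eps(1+t)^me^{\sigma t}$,
\[
\|\eps e^{t\cL}w_0\|_{L^\infty}\le C_1A(t),\qquad|\eps e^{t\cL}\Pi w_0|\ge c_1A(t)\qquad(t\ge0).
\]
Let $w=\omega^\eps-\Omega$ and take $t_0=0$. By \eqref{duhamel} and variation of constants,
\[
w(t)=\eps e^{t\cL}w_0+f(t)+\int_0^te^{(t-s)\cL}Bf(s)\,ds,\qquad f=\eps\big(w_0\circ X^w_{t,0}-w_0\circ X^0_{t,0}\big)+\cN(w).
\]
Suppose that $\|w(s)\|_{L^\infty}\le2C_1A(s)$ on $[0,t]$. Note that $A(s)\le A(t)e^{-\sigma(t-s)}$ and $\theta\Lambda<\sigma$. By \eqref{gronwall} and \eqref{compose},
\[
\|f(t)\|_{L^\infty}\le CA(t)^\theta\Big(\eps e^{\theta\Lambda t}+\int_0^tA(s)e^{\theta\Lambda(t-s)}ds\Big)\le CA(t)^{1+\theta}.
\]
Since $\|e^{t\cL}\|\le Ce^{(1+\theta/2)\sigma t}$ on $C^0$, we get $\|w(t)-\eps e^{t\cL}w_0\|_{L^\infty}\le CA(t)^{1+\theta}$. By continuity, the assumed bound holds until the time $t_\eps\le C|\log\eps|$ at which $A(t_\eps)=\eta_0$. Here $\eta_0$ is a small constant independent of $\eps$. At that time $|\Pi w(t_\eps)|\ge c_1\eta_0/2$.

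The translates $w(t_\eps+t)$ are bounded by $2C_1\eta_0e^{\sigma t}$ for $-t_\eps\le t\le0$. By \eqref{duhamel} and Lemma \ref{basic}(b), they are within $O(\eps)$ of an equicontinuous family. Every limit as $\eps\to0$ satisfies \eqref{volterra}. If $\eta_0$ is small, the limit therefore equals some $w_a$, and $|a|\ge c_1\eta_0/2$. In particular, no limit has zero velocity at time $0$. By compactness, $\liminf_{\eps\to0}\|\cK w(t_\eps)\|_{L^2}>0$. \qed

\section{The unstable manifold of the Taylor--Green vortex}

In this section $\Omega=2\sin x\sin y$, so that $U=(\sin x\cos y,-\cos x\sin y)$ and $\mu=1$. We write $\lambda=\lambda_\star$ and $\sigma=\Re\lambda$. Let $w_\star$ be an eigenfunction for $\lambda$, and let $\varphi=\Delta^{-1}w_\star\in C^1$.

\subsection{The separatrix integral}
On the separatrix $\{0\}\times(0,\pi)$, the steady flow multiplies $\tan(y/2)$ by $e^{-t}$, and $Bw_\star=2\sin y\,\partial_y\varphi$. Changing variables from time to height gives
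\begin{equation}\label{edge}
w_\star(0,y)=\int_{-\infty}^0e^{\lambda t}(Bw_\star)(X^0_{0,t}(0,y))\,dt
=2\tan^\lambda\frac y2\int_y^\pi\tan^{-\lambda}\frac{y'}2\ \partial_y\varphi(0,y')\,dy' .
\end{equation}
In the same way, the integral over all times is
\begin{equation}\label{whole}
\int_{\RR}e^{\lambda t}(Bw_\star)(X^0_{0,t}(0,y))\,dt=2\cM\tan^\lambda\frac y2,\qquad
\cM:=\int_0^\pi\tan^{-\lambda}\frac{y'}2\ \partial_y\varphi(0,y')\,dy' .
\end{equation}
This is a Melnikov integral. After an integration by parts it is a multiple of the integral in \cite[Section 4]{CCDV}.

\begin{lemma}\label{melnikov}
$\cM\neq0$.
\end{lemma}

\begin{proof}
We recall three facts from \cite[Lemma 2.1 and Section 4.1]{CCDV}. First, the eigenfunction has an orthogonal expansion
\[
w_\star=\sum_{j>k\ge0,\ j+k\text{ odd}}c_{jk}E_{jk},\qquad E_{jk}=\cos jx\cos ky+\im(-1)^j\cos kx\cos jy .
\]
Here $\|E_{jk}\|_{L^2}^2=4\pi^2\nu_k$, with $\nu_0=1$ and $\nu_k=1/2$ for $k\ge1$. Second, $\langle(1+2\Delta^{-1})w_\star,w_\star\rangle=0$. This forces $c_{10}\ne0$, and we normalize $c_{10}=1$. Third, the coefficient of $E_{10}$ in $\cL w_\star$ is $-\frac\im2c_{10}+\frac3{20}c_{21}$. Writing $q=j^2+k^2$ and using \eqref{box}, we obtain
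\begin{equation}\label{budget}
c_{21}=\frac{20}3\Big(\lambda+\frac\im2\Big),\qquad
\sum_{j\ge3}\sum_k\nu_k\Big(1-\frac2q\Big)|c_{jk}|^2=1-\frac{40}3\Big|\lambda+\frac\im2\Big|^2\le0.802 .
\end{equation}

Let $J_m=m\int_0^\pi\tan^{-\lambda}(y/2)\sin my\,dy$. Since $\sigma<1/2$, the trace theorem shows that $\cM$ depends continuously on $w_\star\in L^2$. Hence
\[
\cM=\sum_{j,k}c_{jk}\,\frac{J_k+\im(-1)^jJ_j}{q}.
\]
We have $J_0=0$ and $J_1=\pi\lambda/\sin(\pi\lambda/2)\ne0$. Integration by parts gives
\[
J_{m+1}-J_{m-1}=\int_0^\pi\tan^{-\lambda}\frac y2\ (2\sin y\sin my)'\,dy=\frac{2\lambda}mJ_m .
\]
By \eqref{box}, $|\lambda|\le2/3$. By convexity of $s^{-1/3}$, we have $(m+1)^{2/3}-(m-1)^{2/3}\ge\frac43m^{-1/3}$. So $|J_m|\le m^{2/3}|J_1|$ by induction.

The terms $(1,0)$ and $(2,1)$ contribute to $\cM/J_1$ the amount
\[
-\im+\frac43\Big(\lambda+\frac\im2\Big)(1+2\im\lambda)=\frac\im3(8\lambda^2-1).
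\]
Its squared modulus is $\frac19(64|\lambda|^4-16\Re\lambda^2+1)$. On the rectangle \eqref{box} this increases with both $\Re\lambda$ and $|\Im\lambda|$, and it exceeds $1.46$ at $0.1-0.57\im$.

For the other terms, the inequality $(1+s)/(1+s^3)\le4/3$ gives $(j^{2/3}+k^{2/3})/q\le\frac43j^{-4/3}$. Also $\sum_k\nu_k^{-1}=j$ for each $j$. Therefore
\begin{align*}
\sum_{j\ge3}\sum_k\frac{(j^{2/3}+k^{2/3})^2}{\nu_k\,q(q-2)}
&\le\frac{16}9\sum_{j\ge3}\frac{j^{1/3}}{j^2-2}\\
&\le\frac{16}9\Big(\frac{3^{1/3}}7+\frac{4^{1/3}}{14}+\frac{25}{23}\int_{9/2}^\infty s^{-5/3}ds\Big)<1.64 .
\end{align*}
By the Cauchy--Schwarz inequality and \eqref{budget}, the contribution of these terms to $\cM/J_1$ has squared modulus at most $0.802\cdot1.64<1.32$. This is less than $1.46$, so $\cM\ne0$.
\end{proof}

\subsection{Proof of Theorem \ref{TG}}
By \eqref{edge}, $w_\star(0,y)=2\cM\tan^\lambda(y/2)+O(y)$ as $y\to0^+$. So $w_\star\notin C^\alpha$ for $\alpha>\sigma$.

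\smallskip
\textbf{Step 1. Asymptotics.}
For all $\gamma\in(0,\sigma)$ the space $E_\gamma$ is the same plane. By uniqueness, the manifolds $W_\gamma$ agree near $\Omega$. Let $\omega=\Omega+w\not\equiv\Omega$ converge exponentially as $t\to-\infty$. By Theorem \ref{main}(iii), it lies on each $W_\gamma$ for sufficiently negative times. The flow is Lipschitz, so membership of $\omega(t)$ in $C^\alpha$, $\alpha<1$, does not depend on $t$. By Theorem \ref{main}(iv), $\omega(t)\in C^\alpha$ for $\alpha<\sigma$.

Take $\gamma$ so close to $\sigma$ that $\gamma'=(1+\theta)\gamma>\sigma$. By Lemma \ref{basic}(a), $\|\cN(w)(t)\|_{L^\infty}=O(e^{\gamma't})$. Then \eqref{LP} gives $w=e^{t\cL}b+O(e^{\gamma't})$ for some $b\in E_\gamma$. If $b=0$, then Theorem \ref{main} with the rate $\gamma'$, for which $E_{\gamma'}=\{0\}$, would give $w=0$. So, after multiplying $w_\star$ by a nonzero constant,
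\begin{equation}\label{asym}
w(t)=\Re(e^{\lambda t}w_\star)+o(e^{\sigma t})\quad\text{in }L^\infty,\qquad t\to-\infty .
\end{equation}

\smallskip
\textbf{Step 2. Particles that stay near the saddle.}
Let $\sigma<\alpha<1$, and choose $\eps\in(0,1/4)$ with $\alpha(1-2\eps)>\sigma$. Take $y_0>0$ small and $t_1$ very negative. By \eqref{holder}, the entries of $\nabla u$ are then within $\eps$ of those of $\operatorname{diag}(1,-1)$ on $[-y_0,y_0]^2$ for $t\le t_1$. By \eqref{asym}, $|\cK w|\le Ae^{\sigma t}/4$ for some $A$. Consider the moving rectangle
\[
\Sigma(t)=\{|x|\le Ae^{\sigma t},\ |y|\le y_0\}.
\]
If $t_1$ is negative enough, then for $t\le t_1$ it lies in $[-y_0,y_0]^2$, and trajectories cross its horizontal sides strictly inward. They cross its vertical sides strictly outward, because there $\frac{d}{dt}|x|\ge|x|/2-|x|/4>\sigma|x|$.

Start a particle on the top side of $\Sigma(s)$ at a time $s<t_1$. Stop it when it reaches a vertical side, or at time $t_1$ if it has not done so. The value of $x/(Ae^{\sigma t})$ at the stopping time depends continuously on the starting point, and it equals $\pm1$ at the two corners. So it vanishes for some starting point. This gives a trajectory $P_s(t)$ that starts at height $y_0$, stays in $\Sigma(t)$ for $s\le t\le t_1$, and has $x=0$ at time $t_1$.

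\smallskip
\textbf{Step 3. The vorticity of these particles.}
Let $\varpi_s$ be the vorticity carried by $P_s$. Since $\frac d{dt}\Omega(P_s)=-Bw$, for each fixed $\tau>0$ we have
\[
\varpi_s=w(s,P_s(s))+\int_s^{s+\tau}(Bw)(t,P_s(t))\,dt+\Omega(P_s(s+\tau)).
\]
As $s\to-\infty$, $P_s(s+t)$ converges to $X^0_{0,t}(0,y_0)$ uniformly for $0\le t\le\tau$. Since $|\Omega|\le2|x||y|$, it follows that
\[
\limsup_{s\to-\infty}e^{-\sigma s}|\Omega(P_s(s+\tau))|\le Ce^{(\sigma-1)\tau}.
\]
Insert \eqref{asym} in the other two terms, and let first $s\to-\infty$ and then $\tau\to\infty$. By \eqref{edge} and \eqref{whole},
\[
\varpi_s=\Re\big(2\cM\tan^\lambda(y_0/2)\,e^{\lambda s}\big)+o(e^{\sigma s}).
\]
By Lemma \ref{melnikov}, there are $c>0$ and a sequence $s\to-\infty$ such that $|\varpi_s-\varpi_{s'}|\ge ce^{\sigma s}$, where $s'=s+\pi/|\Im\lambda|$.

\smallskip
\textbf{Step 4. Conclusion.}
On $[s',t_1]$, the difference $(\xi_1,\xi_2)=P_s-P_{s'}$ solves a linear system whose matrix has entries within $\eps$ of those of $\operatorname{diag}(1,-1)$. The cone $|\xi_1|>|\xi_2|$ is forward invariant, and $\xi_1(t_1)=0$. Hence $|\xi_1|\le|\xi_2|$ throughout, and $|\xi_2|$ decays at rate at least $1-2\eps$. Thus $|P_s(t_1)-P_{s'}(t_1)|\le Ce^{(1-2\eps)s}$, and
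\[
\|\omega(t_1)\|_{C^\alpha}\ge c\,e^{(\sigma-\alpha(1-2\eps))s}.
\]
The right-hand side tends to infinity as $s\to-\infty$. So $\omega(t_1)\notin C^\alpha$, and by Step 1 the same is true at every time. \qed

\end{document}
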